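\documentclass[12pt,oneside]{article}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fitt}{Fitt}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Gr}{\mathrm{Gr}}

\begin{document}

\title{Purity for $p$-divisible groups and abelian schemes over complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $R$ be a local complete intersection of residue characteristic $p$ in which $p$ is zero or a nonzerodivisor. We show that a $p$-divisible group of height $h$ over the punctured spectrum of $R$ extends over $R$ whenever $\dim R \geq \max\{5,\, 3+h(h-2)/8\}$. There is no condition on the ramification, and $R$ need not be reduced. Thus Grothendieck's purity theorem for \'etale covers holds for $p$-divisible groups, in a codimension depending only on the height. We prove a similar theorem for polarized abelian schemes. In particular, over every regular scheme, abelian schemes of relative dimension $g$ extend across closed subsets of codimension at least $2+g(g-1)/2$.
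\end{abstract}

\tableofcontents

\section{Introduction} \label{sec:1}

Let $p$ be a prime. Let $(R,\fm)$ be a Noetherian local ring, and let $U = \Spec R \setminus \{\fm\}$ be its punctured spectrum. We call $R$ a \textit{complete intersection} if its completion is the quotient of a regular local ring by a regular sequence. Examples include power series rings over a field, the rings $\cO_K[\![s_1,\ldots,s_r]\!]$ for a $p$-adic field $K$ of any ramification degree $e$, and all hypersurface singularities.

Grothendieck proved the following purity theorem for these rings.

\begin{thm} \label{thm:1.1} \emph{(\cite[X, Th\'eor\`eme 3.4 and XI, Th\'eor\`eme 3.13]{sga2})}
Let $R$ be a complete intersection. If $\dim R \geq 3$, then restriction is an equivalence between finite \'etale covers of $\Spec R$ and of $U$. If $\dim R \geq 4$, then $\Pic(U) = 0$. For regular $R$, both statements hold when $\dim R \geq 2$.
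\end{thm}

So \'etale $p$-divisible groups extend from $U$ to $\Spec R$. Abelian schemes also extend when $R$ is regular of residue characteristic $0$ (\cite{grothendieck}). In residue characteristic $p$, the corresponding statements for general $p$-divisible groups and abelian schemes are false. They were asserted for regular rings of mixed characteristic in \cite[Chapter V, Section 6]{faltings-chai}, and disproved by Raynaud and Gabber (cf. \cite[Section 6]{dejong-oort}).

Later work recovered purity by bounding the ramification. Vasiu and Zink \cite{vasiu-zink} treated abelian schemes, and $p$-divisible groups in dimension $2$. Moon \cite{moon} generalized Raynaud's extension theorem \cite[Proposition 2.3.1]{raynaud} to certain formally smooth $\cO_K$-algebras with $e < p-1$, and showed that it fails over $\cO_K[\![s]\!]$ when $e \geq p$. Gabber and Vasiu \cite[Theorem 1]{gabber-vasiu} proved that all $p$-divisible groups over $U$ extend if $R$ is regular with parameters $x_1,\ldots,x_n$, $n \geq 2$, and $p \notin (x_1^p,\ldots,x_n^p)+\fm^{2p-2}$. They also point out that this conclusion fails for every $\cO_K[\![s_1,\ldots,s_r]\!]$ with $e \geq p$ and $r \geq 1$, and for every local $\mathbf{F}_p$-algebra of depth at least $2$.

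The groups in those counterexamples have heights that grow with $\dim R$. We show that this is unavoidable: in each fixed height, purity holds in large codimension, with arbitrary ramification, in characteristic $p$, and over singular bases. For integers $c, d \geq 0$, put
\[
\delta(c,d) = \frac{cd-c-d+\gcd(c,d)}{2}.
\]
This is the largest dimension of the reduced Rapoport-Zink space of a $p$-divisible group of dimension $d$ and height $c+d$. We say that a $p$-divisible group has \textit{type} $(c,d)$ if its fibers in characteristic $p$ have this dimension and height.

\begin{thm} \label{thm:1.2}
Let $R$ be a complete intersection of residue characteristic $p$ in which $p$ is zero or a nonzerodivisor. If
\[
\dim R/pR \geq \max\{4,\ \delta(c,d)+2\},
\]
then every $p$-divisible group of type $(c,d)$ over $U$ extends to a $p$-divisible group over $R$, uniquely up to unique isomorphism.

If $\min\{c,d\} = 2$ and $c+d \leq 9$, this bound cannot be lowered.
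\end{thm}

For abelian schemes with a polarization, no assumption on $p$ is needed.

\begin{thm} \label{thm:1.3}
Let $X$ be a Noetherian scheme and $Z \subset X$ a closed subset. Suppose that for each $z \in Z$, the ring $\cO_{X,z}$ has dimension at least $2+g(g-1)/2$, and is either regular or a complete intersection of dimension at least $4$. Then every polarized abelian scheme of relative dimension $g$ over $X \setminus Z$ extends uniquely over $X$. If the degree of the polarization is invertible on $X$, then $g(g-1)/2$ can be replaced by $\lfloor g^2/4 \rfloor$.
\end{thm}

\noindent An abelian scheme over a normal Noetherian base admits a polarization (\cite[XI, Th\'eor\`eme 1.4]{raynaud-ample}), so for regular $X$ the theorem applies to all abelian schemes. The global form of Theorem \ref{thm:1.2} is Corollary \ref{cor:4.5}. As an application, we show that over a regular base of any ramification, whether a $\mathbf{Z}_p$-representation arises from a $p$-divisible group is decided in a codimension depending only on its rank (Corollary \ref{cor:4.6}). We do not determine the optimal bounds in general. The examples in Section \ref{sec:6} show that they must grow at least linearly in $\min\{c,d\}$ and in $g$.

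Both proofs show that a failure of purity produces a family of dimension $n-1$ inside a single isogeny class, where $n$ is the dimension of the local ring under consideration. For abelian schemes, the family comes from the moduli scheme and from $\ell$-adic monodromy. Neither tool is available for $p$-divisible groups, and we use the Dieudonn\'e crystal to map the perfection of $U \otimes \mathbf{F}_p$ to the Witt vector affine Grassmannian of Zhu \cite{zhu} and Bhatt-Scholze \cite{bhatt-scholze}. Viehmann's dimension formula \cite{viehmann} then gives the bound. Blow-ups of the closed point are used to study extension problems in \cite{dejong-oort} and \cite{gabber-vasiu}, and the passage to perfect rings is in the spirit of the purity theorem for flat cohomology in \cite{cesnavicius-scholze}.

\section{Reduction to the Perfection} \label{sec:2}

In this section we reduce the extension problem to the triviality of one vector bundle over a perfect scheme. For an $R$-algebra $S$, write $U_S = U \times_R S$.

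Suppose $R$ has depth at least $3$. Let $\mathcal{E}$ be a vector bundle on $U$, and let $P$ be a finite $R$-module extending $\mathcal{E}^\vee$. Since $H^i_{\fm}(R) = 0$ for $i \leq 2$, we have
\begin{equation} \label{eq:2.1}
H^i(U,\mathcal{E}) = \mathrm{Ext}^i_R(P,R) \qquad (i = 0,1).
\end{equation}
In particular, $H^0(U,\mathcal{E})$ is finite over $R$, $H^1(U,\mathcal{E})$ has finite length, and $H^1(U,\cO_U) = 0$.

The next lemma is essentially contained in the proof of \cite[Lemma 3]{gabber-vasiu}.

\begin{lem} \label{lem:2.1}
Let $X$ be a Noetherian scheme, and let $j: X' \hookrightarrow X$ be an open immersion with $j_*\cO_{X'} = \cO_X$. Then restriction to $X'$ is fully faithful on finite locally free group schemes and on $p$-divisible groups. A $p$-divisible group $G$ over $X'$ extends over $X$ if and only if
\begin{itemize}
\item the sheaf $\mathcal{A}_m = j_*\cO_{G[p^m]}$ is locally free for every $m \geq 1$; and
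\item the resulting group schemes $G_m = \Spec \mathcal{A}_m$ form a $p$-divisible group over the residue field of each point of $X \setminus X'$.
\end{itemize}
These conditions can be checked over the local rings of $X$, and after flat local extensions of them.
\end{lem}

\begin{proof}
A vector bundle $\mathcal{E}$ on $X$ satisfies $\mathcal{E} = j_*j^*\mathcal{E}$. This gives full faithfulness and the necessity of the conditions. It also shows that, when the $\mathcal{A}_m$ are locally free, the group laws, the maps $G_m \to G_{m+1}$, and the maps $\pi_m: G_{m+1} \to G_1$ induced by $p^m$ extend over $X$.

Assume both conditions. By Nakayama's lemma and the fiber criterion for flatness, $G_m \to G_{m+1}$ is a closed immersion and $\pi_m$ is faithfully flat. Then $G_m \subset \ker \pi_m = G_{m+1}[p^m]$ are finite locally free of the same order, so they are equal. Hence the $G_m$ form a $p$-divisible group.

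Finally, $\mathcal{A}_m$ is coherent, being the dual of any coherent extension of $\cO_{G[p^m]}^\vee$. Its formation commutes with flat base change, and the last assertion follows.
\end{proof}

For the rest of this section, assume that $R$ is a complete intersection which is complete, that its residue field $k$ is algebraically closed of characteristic $p$, that $p$ is zero or a nonzerodivisor in $R$, and that $\dim R/pR \geq 3$. Let $A = \varinjlim_{x \mapsto x^p} R/pR$ be the perfection of $R/pR$. It is a local ring with residue field $k$. Passing to the limit in (\ref{eq:2.1}) for $R/pR$ gives
\begin{equation} \label{eq:2.2}
H^0(U_A,\cO) = A, \qquad H^1(U_A,\cO) = 0.
\end{equation}

\begin{lem} \label{lem:2.2}
A vector bundle $\mathcal{E}$ on $U$ whose pullback to $U_A$ is free is itself free.
\end{lem}

\begin{proof}
First suppose $pR = 0$. Write $R = P/(f_1,\ldots,f_r)$, with $P$ a power series ring over $k$ and $f_1,\ldots,f_r$ a regular sequence. For some power $q$ of $p$, the pullback of $\mathcal{E}$ by the $q$-th power Frobenius of $U$ is free. Let $R' = P/(f_1^q,\ldots,f_r^q)$. The map $R \to R'$, $x \mapsto x^q$, is finite free, as it is a base change of the Frobenius of $P$. Let $\mathcal{E}'$ be the pullback of $\mathcal{E}$ along this map to the punctured spectrum $U'$ of $R'$.

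The restriction of $\mathcal{E}'$ to the closed subscheme $U \subset U'$ is free. The kernel of the quotient map $R' \to R$ is nilpotent, and monomials in the $f_i$ give it a finite filtration with graded pieces isomorphic to $R$. Since $H^1(U,\cO_U) = 0$, a basis of $\mathcal{E}'|_U$ lifts to a basis of $\mathcal{E}'$. So $H^0(U,\mathcal{E}) \otimes_R R' = H^0(U',\mathcal{E}')$ is free, and $H^0(U,\mathcal{E})$ is free by flat descent.

Now suppose $p$ is a nonzerodivisor. By the first case, $\mathcal{E}/p\mathcal{E}$ is free on $U_{R/pR}$, so $H^1(U,\mathcal{E}/p\mathcal{E}) = 0$. Thus $p$ acts surjectively on the finite module $H^1(U,\mathcal{E})$, which must vanish. Hence $H^0(U,\mathcal{E})$ is a finite $p$-torsion free module whose reduction modulo $p$ is the free module $H^0(U,\mathcal{E}/p\mathcal{E})$. It is therefore free.
\end{proof}

Let $\mathbb{D}(G)$ denote the Dieudonn\'e crystal of a $p$-divisible group $G$ in characteristic $p$. It is a locally free crystal on the big crystalline site, of rank equal to the height of $G$ (\cite[Section 3.3]{bbm}). Write $\sigma$ for the Witt vector Frobenius. We use the following theorem of Gabber.

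\begin{thm} \label{thm:2.3} \emph{(cf. \cite[Theorem D]{lau})}
For a perfect $\mathbf{F}_p$-algebra $C$, evaluation of $\mathbb{D}$ on $W(C)$ is an anti-equivalence from $p$-divisible groups over $C$ to finite projective $W(C)$-modules with a $\sigma$-linear map $F$ and a $\sigma^{-1}$-linear map $V$ such that $FV = VF = p$.
\end{thm}

For a perfect scheme $S$, a \textit{vector bundle over} $W(\cO_S)$ will mean a finite projective $W(C)$-module for each affine open $\Spec C \subset S$, compatibly with base change. A $p$-divisible group over $S$ gives such a bundle, which we call its Dieudonn\'e module.

\begin{prop} \label{prop:2.4}
Let $G$ be a $p$-divisible group over $U$, and let $M$ be the Dieudonn\'e module of its pullback to $U_A$. If $M/pM$ is free on $U_A$, then $G$ extends over $R$.
\end{prop}

\begin{proof}
By (\ref{eq:2.2}), a basis of $M/pM$ lifts successively to each $M/p^iM$. So $M$ is free, and the matrices of $F$ and $V$ have entries in $H^0(U_A,W(\cO)) = W(A)$. By Theorem \ref{thm:2.3}, $G_{U_A}$ extends to a $p$-divisible group $G'$ over $A$.

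Each $\cO_{G[p^m]}$ therefore becomes free on $U_A$, and it is free on $U$ by Lemma \ref{lem:2.2}. Let $G_m$ be the resulting group schemes over $R$. The inductive systems $(G_m \otimes_R A)$ and $(G'[p^m])$ agree over $U_A$, hence over $A$ by (\ref{eq:2.2}). So $(G_m \otimes_R k)$ is a $p$-divisible group, and Lemma \ref{lem:2.1} applies.
\end{proof}

\section{Dieudonn\'e Crystals and Lattices} \label{sec:3}

We keep the assumptions and notation of the last part of Section \ref{sec:2}, and suppose in addition that $pR = 0$. Let $n = \dim R \geq 3$, let $G$ be a $p$-divisible group of height $h$ over $U$, and let $M$ be its Dieudonn\'e module on $U_A$.

For a perfect scheme $S$, a \textit{lattice} in $W(\cO_S)[\frac1p]^s$ is a submodule which is a vector bundle over $W(\cO_S)$ and which spans after inverting $p$. Our goal is to describe $M$ by a lattice on $U_A$, together with operators that are defined over all of $A$.

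\begin{prop} \label{prop:3.1}
There exist integers $s, a \geq 0$, a lattice $L$ on $U_A$ with
\[
p^aW(\cO)^s \subset L \subset W(\cO)^s,
\]
and operators $\pi, F, V$ on $W(A)[\frac1p]^s$ with the following properties:
\begin{itemize}
\item $\pi$ is a linear idempotent, $F$ is $\sigma$-linear, and $V$ is $\sigma^{-1}$-linear;
\item $\pi F = F\pi = F$, $\pi V = V\pi = V$, and $FV = VF = p\pi$;
\item $L$ is stable under $\pi, F, V$, and $(\pi L, F, V)$ is isomorphic to $M$.
\end{itemize}
\end{prop}

We work on a Noetherian $p$-adic thickening, a formal version of the enlargements of Ogus \cite{ogus}. Let $\mathfrak{S} = W(k)[\![x_1,\ldots,x_{n+r}]\!]$, and choose $f_1,\ldots,f_r \in \mathfrak{S}$ such that $p,f_1,\ldots,f_r$ is a regular sequence with quotient $R$. Put
\[
B = \mathfrak{S}\langle T_1,\ldots,T_r\rangle/(pT_1-f_1,\ldots,pT_r-f_r),
\]
where the brackets denote the $p$-adically completed polynomial ring. The ring $B$ is Noetherian and $p$-adically complete, with $B/pB = R[T_1,\ldots,T_r]$. It is $p$-torsion free, since $p, pT_1-f_1,\ldots,pT_r-f_r$ is a regular sequence which can be permuted at each maximal ideal containing it.

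For $g \in \fm$, let $B_g$ be the $p$-adic completion of the localization of $B$ at a lift of $g$. With the canonical divided powers on $(p)$, the ring $B_g/p^iB_g$ is a divided power thickening of the $U$-scheme $\Spec R[\frac1g][T_1,\ldots,T_r]$. Evaluating $\mathbb{D}(G)$ and taking the limit over $i$, we obtain projective $B_g$-modules $N_g$ of rank $h$, compatible with further localization. They form a sheaf on the open formal subscheme of $\mathrm{Spf}\, B$ lying over $U$. Let $N$ be its module of global sections.

The proof of the following lemma follows the method of \cite[IX]{sga2}.

\begin{lem} \label{lem:3.2}
The $B$-module $N$ is finite and $p$-torsion free, and $N \otimes_B B_g \cong N_g$ for every $g \in \fm$.
\end{lem}

\begin{proof}
Cover $U$ by finitely many opens $\Spec R[\frac1g]$, and let $C^\bullet$ be the \v{C}ech complex of the $N_g$. Its terms are $p$-torsion free and $p$-adically complete, and $H^0(C^\bullet) = N$. If $\mathcal{H}$ is the vector bundle on $U$ given by $\mathbb{D}(G)$, then
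\[
H^i(C^\bullet/p) = H^i(U,\mathcal{H}) \otimes_R R[T_1,\ldots,T_r].
\]
By (\ref{eq:2.1}), this is finite over $B$ for $i = 0,1$, and is killed by a power of $\fm$ for $i = 1$.

The module $H^i(C^\bullet)$ is derived $p$-complete, and $H^i(C^\bullet)/p$ embeds in $H^i(C^\bullet/p)$. By Nakayama's lemma for derived complete modules, $N$ and $H^1(C^\bullet)$ are finite over $B$. The support of $H^1(C^\bullet)[p]$ is then contained in that of $H^1(C^\bullet)/p$, so this module vanishes after inverting $g$. The exact sequence
\[
0 \to N/pN \to H^0(C^\bullet/p) \to H^1(C^\bullet)[p] \to 0
\]
shows that $N \otimes_B B_g \to N_g$ is an isomorphism modulo $p$. Both sides are finite over $B_g$ and the target is $p$-torsion free, so the map is an isomorphism.
\end{proof}

Next we use the familiar principle that a coherent module with connection in characteristic $0$ is locally free.

\begin{lem} \label{lem:3.3}
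The $B[\frac1p]$-module $N[\frac1p]$ is projective of rank $h$.
\end{lem}

\begin{proof}
The map $B \to \prod_g B_g$ is injective, because it is so modulo $p$ and the target is $p$-torsion free. By Lemma \ref{lem:3.2}, it follows that $\Fitt_{h-1}(N) = 0$. It remains to show that $J = \Fitt_h(N)$ contains a power of $p$.

For $1 \leq j \leq n+r$, the derivation
\[
\partial_j = p\frac{\partial}{\partial x_j} + \sum_{i=1}^r \frac{\partial f_i}{\partial x_j}\frac{\partial}{\partial T_i}
\]
kills each $pT_i-f_i$, so it acts on $B$ and on the $B_g$. Consider the two maps $B_g \to B_g[\epsilon]/(\epsilon^2)$ given by $b \mapsto b$ and $b \mapsto b+\epsilon\,\partial_j b$. Modulo $p$, both are maps of $R$-algebras, since $\partial_j(\mathfrak{S}) \subset p\mathfrak{S}$. The crystal property identifies the two pullbacks of $N_g$, by an isomorphism which is the identity modulo $\epsilon$. Taking global sections, we obtain an additive map $\nabla_j: N \to N$ with
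\[
\nabla_j(bv) = \partial_j(b)v + b\nabla_j(v).
\]
Thus $1+\epsilon\nabla_j$ is an automorphism of $N[\epsilon]$, semilinear over the automorphism $1+\epsilon\partial_j$ of $B[\epsilon]$. Since Fitting ideals commute with base change, $\partial_j(J) \subset J$.

Suppose $\mathfrak{q}$ is a prime minimal over $J$ with $p \notin \mathfrak{q}$. The nilradical of the $\mathbf{Q}$-algebra $(B/J)_{\mathfrak{q}}$ is stable under derivations, so the $\partial_j$ act on the domain $C = B/\mathfrak{q}$. By Lemma \ref{lem:3.2}, $JB_g = B_g$ for all $g \in \fm$. Hence $C/pC$ is killed by a power of $\fm$, and is finite over $k[T_1,\ldots,T_r]$. Therefore $C$ is finite over $W(k)\langle T_1,\ldots,T_r\rangle$.

Since $n+r > r$, there are $c_j \in C$, not all zero, such that $\partial = \sum_j c_j\partial_j$ kills $T_1,\ldots,T_r$. Then $\partial$ kills the image of $W(k)\langle T_1,\ldots,T_r\rangle$. As $C$ is a domain of characteristic $0$ integral over this image, $\partial = 0$. This contradicts $\partial x_j = pc_j$. So every prime containing $J$ contains $p$.
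\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:3.1}]
Choose a surjection $\beta: B^s \to N$. By Lemma \ref{lem:3.3}, there is a map $\alpha: N \to B^s$ with $\beta\alpha = p^a$ for some $a \geq 0$. The two maps
\[
\iota = (\alpha,\mathrm{incl}): N \oplus \ker\beta \to B^s, \qquad
(\beta,\ p^a-\alpha\beta): B^s \to N \oplus \ker\beta
\]
have both composites equal to $p^a$. By Lemma \ref{lem:3.2}, $N \oplus \ker\beta$ becomes projective over each $B_g$.

The Frobenius lift $x_j \mapsto x_j^p$ on $\mathfrak{S}$ gives a map $\mathfrak{S} \to W(A)$ lifting $\mathfrak{S} \to A$. It sends each $f_i$ into $pW(A)$. Since $W(A)$ is $p$-torsion free and $p$-adically complete, this map extends to $B \to W(A)$, and then to $B_g \to W(A[\frac1g])$. By the crystal property, the pullback of $N$ to $W(\cO_{U_A})$ is $M$.

Let $L$ be the image of the pullback of $\iota$ to $W(\cO_{U_A})$. It is a lattice between $p^aW(\cO)^s$ and $W(\cO)^s$. Writing $F_M, V_M$ for the operators on $M$, define
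\[
\pi = p^{-a}\alpha\beta, \qquad F = p^{-a}\alpha F_M\beta, \qquad V = p^{-a}\alpha V_M\beta.
\]
The maps $\alpha F_M\beta$ and $\alpha V_M\beta$ are semilinear endomorphisms of $W(\cO)^s$ on $U_A$, so their matrices have entries in $W(A)$ by (\ref{eq:2.2}). The required identities follow from $\beta\alpha = p^a$. On the summand $\alpha(M)$ of $L$, the three operators act as $1, F_M, V_M$, and they kill the other summand.
\end{proof}

\section{Extending $p$-divisible Groups} \label{sec:4}

We will extend the lattice $L$ over a blow-up of $\Spec R$, and then show that $\pi L$ is constant along the closed fiber. For a Noetherian $\mathbf{F}_p$-scheme $Y$, we write $Y_{\perf}$ for its perfection. We identify $\Pic(Y_{\perf})$ with $\Pic(Y)[\frac1p]$, so that ampleness, nefness and intersection numbers are computed on $Y$. The following results are due to Bhatt and Scholze.

\begin{thm} \label{thm:4.1} \emph{(\cite[Theorems 1.1 and 1.3, Sections 5 and 8]{bhatt-scholze})}
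\begin{enumerate}
\item The functor of lattices $p^aW(\cO)^s \subset L \subset W(\cO)^s$ on perfect schemes is represented by the perfection $\Gr_{s,a}$ of a projective $\mathbf{F}_p$-scheme.
\item To a $p$-power torsion module $Q$ which is the cokernel of an injection of vector bundles over $W(\cO_S)$, one can attach a line bundle $\det Q$ on $S$. It is compatible with base change, multiplicative in short exact sequences, and equal to the usual determinant when $Q$ is a vector bundle on $S$. For the universal lattice, $\det(W(\cO)^s/L)$ is ample on $\Gr_{s,a}$.
\item Let $Y \to X$ be a proper surjective map of Noetherian $\mathbf{F}_p$-schemes with connected geometric fibers. A vector bundle on $Y_{\perf}$ which is trivial on all geometric fibers of $Y_{\perf} \to X_{\perf}$ descends to $X_{\perf}$.
\end{enumerate}
\end{thm}

\begin{lem} \label{lem:4.2}
Let $k$ be algebraically closed of characteristic $p$, and let $(N_0,F,V)$ be the isocrystal of a $p$-divisible group of type $(c,d)$ over $k$. Let $Z$ be a connected projective $k$-scheme, and let $M \subset N_0 \otimes_{W(k)} W(\cO)$ be a lattice on $Z_{\perf}$ stable under $F$ and $V$. Then $\lambda = \det(M/FM)$ is nef, and $\lambda^i \cdot [Z'] = 0$ for each subvariety $Z' \subset Z$ of dimension $i > \delta(c,d)$. If $\lambda$ is numerically trivial, then $M$ is the pullback of a lattice in $N_0$.
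\end{lem}

\begin{proof}
Choose an $F$-stable lattice in $N_0$ whose pullback $\Lambda$ to $Z_{\perf}$ contains $M$. After a choice of basis, $M \subset \Lambda$ defines a map $f: Z_{\perf} \to \Gr_{c+d,a} \otimes k$ for some $a$. The line bundle $\mathcal{L} = \det(\Lambda/M)$ is the pullback of an ample one. Compute $\det(\Lambda/FM)$ from the two filtrations
\[
FM \subset M \subset \Lambda, \qquad FM \subset F\Lambda \subset \Lambda.
\]
Here $\Lambda/F\Lambda$ is constant, and $F\Lambda/FM \cong \sigma^*(\Lambda/M)$ has determinant $\mathcal{L}^p$. Hence $\lambda \cong \mathcal{L}^{p-1}$. This shows that $\lambda$ is nef, and that $f$ is constant if $\lambda$ is numerically trivial. It remains to prove that $\dim f(Z_{\perf}) \leq \delta(c,d)$.

By Dieudonn\'e theory, a geometric point of the image of $f$ gives a point of the reduced Rapoport-Zink space $\mathcal{M}_{\mathrm{red}}$ of $N_0$ (\cite[Theorem 2.16]{rapoport-zink}). The corresponding lattice is therefore defined over a perfect field of transcendence degree at most $\dim \mathcal{M}_{\mathrm{red}}$ over $k$.

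Let the simple summands of $N_0$ have slopes $d_j/(c_j+d_j)$ in increasing order, with $c_j, d_j$ coprime. By \cite[Theorem B]{viehmann},
\[
\dim \mathcal{M}_{\mathrm{red}} = \sum_j \frac{(c_j-1)(d_j-1)}{2} + \sum_{j<j'} d_jc_{j'}.
\]
This counts the integer points $(x,y)$ with $0 \leq x < c$ and $y > 0$ which lie on or below the convex polygon from $(0,0)$ to $(c,d)$ with successive edges $(c_j,d_j)$. Replacing the polygon by the line segment with the same endpoints, we get
\begin{equation} \label{eq:4.1}
\dim \mathcal{M}_{\mathrm{red}} \leq \sum_{0 \leq x < c} \left\lfloor \frac{dx}{c} \right\rfloor = \delta(c,d).
\end{equation}
This proves the lemma.
\end{proof}

The next statement combines the negativity lemma of birational geometry with the monotonicity of mixed multiplicities. We include the proof.

\begin{lem} \label{lem:4.3}
Let $S$ be a complete Noetherian local domain of characteristic $p$ and dimension $n \geq 2$. Let $Y$ be the normalized blow-up of $\Spec S$ in an ideal primary to the maximal ideal, and let $Z_1,\ldots,Z_l$ be the irreducible components of the closed fiber $Z$. Let $D$ be a Cartier divisor supported on $Z$ such that $\lambda = \cO(-D)$ is nef on $Z$. If $\lambda^{n-1} \cdot [Z_i] = 0$ for all $i$, then $D = 0$.
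\end{lem}

\begin{proof}
Let $E = \sum e_iZ_i$ be the exceptional Cartier divisor. Then all $e_i > 0$, and $\eta = \cO(-E)$ is ample. Each $Z_i$ has dimension $n-1$, and $Z$ is connected since $Y$ is integral and $S$ is complete. Write $D = \sum d_iZ_i$, and let $t = \min_i d_i/e_i$. Then $\Delta = D-tE$ is an effective $\mathbf{Q}$-Cartier divisor whose support omits some $Z_i$.

Suppose $t > 0$. Put $a_j = \lambda^j\eta^{n-1-j} \cdot [E]$, so that $a_0 > 0$. By the commutativity of intersection with Cartier divisors (\cite[Theorem 2.4 and Section 20.1]{fulton}), we have $\lambda \cdot [E] = \eta \cdot [D]$ in the Chow group of $Z$. As $\Delta$ is effective and $\lambda, \eta$ are nef,
\[
a_{j+1} = \lambda^j\eta^{n-1-j} \cdot [D] \geq t\,a_j \qquad (0 \leq j \leq n-2).
\]
Thus $\lambda^{n-1} \cdot [E] > 0$, contrary to the hypothesis.

So $t \leq 0$, and $-\Delta = -D+|t|(-E)$ is nef. If $\Delta \neq 0$, then by connectedness some $Z_i$ meets the support of $\Delta$ without being contained in it. This gives $\Delta \cdot \eta^{n-2} \cdot [Z_i] > 0$, contradicting nefness. Hence $D = tE$. Since $-D$ is nef and $-E$ is ample, $t$ cannot be negative. So $D = 0$.
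\end{proof}

We can now prove the first assertion of Theorem \ref{thm:1.2}.

\begin{thm} \label{thm:4.4}
Let $R$ be a complete intersection of residue characteristic $p$ in which $p$ is zero or a nonzerodivisor. Suppose $n = \dim R/pR$ satisfies $n \geq 4$ and $n \geq \delta(c,d)+2$. Then every $p$-divisible group $G$ of type $(c,d)$ over $U$ extends uniquely over $R$.
\end{thm}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:2.1}. There is a flat local map $R \to R'$ such that $R'$ is a complete Noetherian local ring with maximal ideal $\fm R'$ and algebraically closed residue field. The ring $R'$ satisfies the same hypotheses. By Lemma \ref{lem:2.1}, we may thus assume that $R$ is complete with algebraically closed residue field $k$.

By Proposition \ref{prop:2.4}, it suffices to show that $M/pM$ is free on $U_A$. This statement only involves $R/pR$, so we assume from now on that $pR = 0$. By Theorem \ref{thm:1.1}, $\Pic(U) = 0$, and hence $\Pic(U_A) = 0$.

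\medskip
\noindent\textit{Step 1: extension over a blow-up.}
Take $L,\pi,F,V$ as in Proposition \ref{prop:3.1}. The lattice $L$ defines a map $U_A \to \Gr_{s,a}$. Embed $\Gr_{s,a}$ in the perfection of a projective space. Since $\Pic(U_A) = 0$, the map is given by elements $b_0,\ldots,b_m \in A$ with no common zero on $U_A$. For a suitable power $q$ of $p$, the $b_i^q$ lift to $R$. Let $I$ be the ideal generated by such lifts.

Let $Y$ be the blow-up of $\Spec R$ in the $\fm$-primary ideal $\fm I$, and let $Z$ be its closed fiber. The connected scheme $U$ is a dense open subscheme of $Y$. Hence $Y$ is connected, and so is $Z$ since $R$ is complete. As $I\cO_Y$ is invertible, our map extends to $Y_{\perf}$, and by density the extension takes values in $\Gr_{s,a}$. So $L$ extends to a lattice $L_Y$ on $Y_{\perf}$.

The operators $\pi,F,V$ are defined over $W(A)[\frac1p]$, so they act on $L_Y[\frac1p]$. We claim that they preserve $L_Y$. For an injection $C \hookrightarrow C'$ of perfect rings, we have $W(C)[\frac1p] \cap W(C') = W(C)$. Apply this to the matrix entries of the operators in a basis of $L_Y$ over a small affine open $\Spec C$, with $\Spec C'$ the complement of the exceptional divisor. This proves the claim.

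Therefore $M_Y = \pi L_Y$ is a vector bundle over $W(\cO_{Y_{\perf}})$ extending $M$, and it carries $F$ and $V$ with $FV = VF = p$. The fiber ranks of $M_Y/FM_Y$ and $M_Y/VM_Y$ are upper semicontinuous with sum $c+d$. So they are constant, and $M_Y$ has type $(c,d)$ at every point. Let
\[
\lambda = \det(M_Y/FM_Y) \in \Pic(Y)[\tfrac1p].
\]

\medskip
\noindent\textit{Step 2: the closed fiber lies in one isogeny class.}
The map $Z_{\perf} \to \Spec A$ factors through $\Spec k$. Hence the restrictions of $\pi,F,V$ to $Z_{\perf}$ are the pullbacks of operators $\pi_0,F_0,V_0$ on $W(k)[\frac1p]^s$. It follows that the restriction $M_Z$ of $M_Y$ is a lattice, stable under $F_0$ and $V_0$, in the constant isocrystal $N_0 = \pi_0W(k)[\frac1p]^s$. Specializing at a $k$-point of $Z$ shows that $N_0$ is the isocrystal of a $p$-divisible group of type $(c,d)$.

By Lemma \ref{lem:4.2}, $\lambda$ is nef on $Z$. Since $n-1 > \delta(c,d)$, the same lemma shows that $\lambda^{n-1}$ has degree $0$ on each subvariety of $Z$ of dimension $n-1$.

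\medskip
\noindent\textit{Step 3: the lattice is constant on the closed fiber.}
Let $Y'$ be the normalization of an irreducible component of $Y_{\mathrm{red}}$. It is finite over $Y$, and it is a normalized blow-up of $R/\mathfrak{p}$ for a minimal prime $\mathfrak{p}$. Note that $\dim R/\mathfrak{p} = n$. Since $\Pic(U) = 0$, a positive power of $\lambda$ pulls back to $\cO(-D)$ for a Cartier divisor $D$ supported on the closed fiber of $Y'$. By Step 2 and the projection formula, Lemma \ref{lem:4.3} applies, and $D = 0$.

The closed fibers of the various $Y'$ cover $Z$, so $\lambda$ is numerically trivial on $Z$. By Lemma \ref{lem:4.2}, $M_Z$ is constant. In particular, $M_Y/pM_Y$ is trivial on $Z_{\perf}$. All other fibers of $Y \to \Spec R$ are points. By Theorem \ref{thm:4.1}(3), $M_Y/pM_Y$ descends to a vector bundle over the local ring $A$. Hence $M/pM$ is free on $U_A$.
\end{proof}

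For $h \geq 1$, put $\nu(h) = \max\{5,\ 3+h(h-2)/8\}$. If $c \geq d \geq 1$ and $c+d = h$, then
\[
\delta(c,d) \leq \frac{c(d-1)}{2} \leq \frac{h(h-2)}{8}.
\]
Also $\delta$ is symmetric and $\delta(h,0) = 0$. So $\dim R \geq \nu(h)$ implies the dimension hypothesis of Theorem \ref{thm:4.4} for every type of height $h$.

\begin{cor} \label{cor:4.5}
Let $X$ be a Noetherian scheme which is flat over $\mathbf{Z}$ or is an $\mathbf{F}_p$-scheme. Let $Z \subset X$ be a closed subset such that $\cO_{X,z}$ is a complete intersection of dimension at least $\nu(h)$ for each $z \in Z$. Then restriction is an equivalence between $p$-divisible groups of height $h$ over $X$ and over $X \setminus Z$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:2.1}, it suffices to extend a given group over each $\cO_{X,z}$. We use induction on $\dim \cO_{X,z}$. By the induction hypothesis and Lemma \ref{lem:2.1}, the group extends over the punctured spectrum of $\cO_{X,z}$. If $p$ is invertible at $z$, the group is \'etale and Theorem \ref{thm:1.1} applies. Otherwise it has a well-defined type, because the punctured spectrum of $\cO_{X,z}/(p)$ is connected, and Theorem \ref{thm:4.4} applies.
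\end{proof}

The next corollary covers the base rings of \cite{moon} for every ramification degree.

\begin{cor} \label{cor:4.6}
Let $S$ be a regular domain of characteristic $0$, and let $G$ be a $p$-divisible group of height $h$ over $S[\frac1p]$. If $G$ extends over $S_{\mathfrak{p}}$ for every prime $\mathfrak{p}$ of height less than $\nu(h)$, then $G$ extends over $S$.
\end{cor}

\begin{proof}
The Hopf algebra of $G[p^m]$, together with its extensions at the finitely many height one primes containing $p$, determines a finite reflexive $S$-module $\mathcal{A}_m$. By Tate's full faithfulness theorem \cite[Theorem 4]{tate}, whenever $G$ extends over $S_{\mathfrak{p}}$, the Hopf algebra of the $p^m$-torsion of the extension is $(\mathcal{A}_m)_{\mathfrak{p}}$. So if $G$ extends at all primes strictly contained in $\mathfrak{p}$, the $\mathcal{A}_m$ define a $p$-divisible group over the punctured spectrum of $S_{\mathfrak{p}}$. By Corollary \ref{cor:4.5} and induction on the height of $\mathfrak{p}$, the group $G$ extends at every prime. The $\mathcal{A}_m$ then define an extension over $S$.
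\end{proof}

\section{Extending Abelian Schemes} \label{sec:5}

For polarized abelian schemes, the moduli scheme takes the place of the Grassmannian. We first prove a criterion of N\'eron-Ogg-Shafarevich type. The use of constant $\ell$-adic monodromy to produce an isogeny from a constant abelian variety goes back to \cite{grothendieck} and \cite{oort}.

\begin{prop} \label{prop:5.1}
Let $R$ be a Noetherian local ring of depth at least $2$ such that $\Pic(U)$ is torsion, and let $\ell$ be a prime invertible in $R$. Let $\mathcal{X}$ be a polarized abelian scheme of relative dimension $g$ over $U$ such that $\mathcal{X}[\ell^\infty]$ is constant. Put $\delta = \lfloor g^2/4 \rfloor$ if the degree of the polarization is invertible in $R$, and $\delta = g(g-1)/2$ otherwise. If $\dim R \geq \delta+2$, then $\mathcal{X}$ extends to a polarized abelian scheme over $R$.
\end{prop}

\begin{proof}
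Let $k$ be the residue field of $R$, and let $n = \dim R$. A level structure of sufficiently large $\ell$-power level gives a map $U \to \mathcal{N}$ to a fine moduli scheme of polarized abelian schemes, which is quasi-projective (\cite[Theorem 7.9]{git}). Since $\Pic(U)$ is torsion, we can choose an immersion $\mathcal{N} \subset \mathbf{P}^m$ such that $\cO(1)$ becomes trivial on $U$. Then $U \to \mathbf{P}^m$ is given by elements $b_0,\ldots,b_m \in R$. The ideal $I$ which they generate is either $\fm$-primary or the unit ideal.

Let $\cO$ be a discrete valuation ring with a local map $R \to \cO$ that sends the generic point into $U$. By the N\'eron-Ogg-Shafarevich criterion (\cite[Section 7.4, Theorem 5]{blr}), the generic fiber of $\mathcal{X}$ has good reduction over $\cO$. The polarization and the level structure extend, giving a map $\Spec \cO \to \mathcal{N}$. All $\ell$-power torsion points of the special fiber are rational.

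If $I = R$, then our map extends to $\Spec R \to \mathbf{P}^m$. It factors through the schematic closure of $\mathcal{N}$, as $U$ is schematically dense. By the previous paragraph, the closed point maps into $\mathcal{N}$. So $\mathcal{X}$ extends.

Suppose that $I$ is $\fm$-primary, and let $Y \subset \mathbf{P}^m_R$ be its blow-up. The closed fiber has dimension $n-1$. Let $\xi \in \mathbf{P}^m_k$ be the generic point of a component of that dimension. The ring $\cO_{Y,\xi}$ has dimension $1$, and its minimal primes lie over $U$. By the Krull-Akizuki theorem, there is a ring $\cO$ as above which is centered at $\xi$ and whose residue field is finite over $\kappa(\xi)$. Let $K$ be a compositum of this residue field with $\overline{k}$. We obtain a polarized abelian variety $X$ with level structure over the finitely generated extension $K/\overline{k}$. Its $\ell$-power torsion is rational, and its moduli point has transcendence degree $n-1$ over $\overline{k}$.

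Let $\tau: X_0 \otimes_{\overline{k}} K \to X$ be the $K/\overline{k}$-trace. The kernel of $\tau$ is infinitesimal, and by the Lang-N\'eron theorem $X(K)/\tau X_0(\overline{k})$ is finitely generated (see \cite{conrad} for both statements). The divisible group $X[\ell^\infty](K)$ therefore lies in the image of $\tau$, so $\tau$ is an isogeny.

In characteristic $0$, $\tau$ is an isomorphism. In characteristic $p$, it defines a $K$-point of the reduced Rapoport-Zink space of $X_0[p^\infty]$, which has dimension at most $\delta(g,g) = g(g-1)/2$ by (\ref{eq:4.1}). The pullback of the polarization by $\tau$ is defined over $\overline{k}$, since homomorphisms of abelian varieties over an algebraically closed field are unchanged by field extension. So if the degree of the polarization is prime to $p$, this point lies in a Rapoport-Zink space of principally polarized $p$-divisible groups. Its reduced scheme has dimension at most $\lfloor g^2/4 \rfloor$, by the dimension formula of \cite{viehmann-polarized}.

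In every case, $\ker\tau$, and hence $X$, is defined over a subfield of $K$ of transcendence degree at most $\delta$ over $\overline{k}$. The polarization and the level structure are defined over the algebraic closure of this subfield. Thus $n-1 \leq \delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.3}]
The scheme of isomorphisms between two polarized abelian schemes is finite over the base, and $X$ has depth at least $2$ along $Z$. So isomorphisms extend uniquely across $Z$, and this remains true after \'etale base change. This proves uniqueness. Since descent is effective for polarized abelian schemes, it also shows that existence can be checked \'etale locally.

Let $z$ be a generic point of $Z$, and let $R$ be the strict henselization of $\cO_{X,z}$. By Theorem \ref{thm:1.1}, its punctured spectrum is simply connected and has trivial Picard group. Proposition \ref{prop:5.1} gives an extension over $R$. It spreads out to an \'etale neighborhood of $z$, and descends to a Zariski neighborhood. The theorem follows by Noetherian induction on $Z$.
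\end{proof}

\section{Counterexamples in Small Codimension} \label{sec:6}

In this section we complete the proof of Theorem \ref{thm:1.2}. Let $k$ be algebraically closed of characteristic $p$. The examples are variants of the pencil of Moret-Bailly \cite{moret-bailly}, and the first one below is well known (cf. \cite[Section 1]{gabber-vasiu}).

\begin{lem} \label{lem:6.1}
Let $S$ be a finitely generated nonnegatively graded $k$-algebra with $S_0 = k$, and suppose its local ring $R$ at the vertex $o$ has depth at least $2$. Let $G_0$ be a $p$-divisible group over $k$, and let $H$ be a finite locally free subgroup of $G_0$ over $\Spec S \setminus \{o\}$. Suppose that $H$ is constant along two $\mathbf{G}_m$-orbits, with different values. Then $(G_0/H)|_U$ does not extend over $R$.
\end{lem}

\begin{proof}
Suppose it extends. By Lemma \ref{lem:2.1}, the quotient isogeny extends, and so does an inverse of it up to a power of $p$. The extended map is then an isogeny, and its kernel is a finite locally free subgroup of $G_0$ over $R$ extending $H|_U$. Each orbit has $o$ in its closure, so the fiber of this subgroup at $o$ equals both values. This is a contradiction.
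\end{proof}

\begin{prop} \label{prop:6.2}
Let $c,d \geq 2$. There is a $p$-divisible group of type $(c,d)$ over $U$ which does not extend over $R$, for a local $k$-algebra $R$ of each of the following kinds:
\begin{enumerate}
\item a regular ring of dimension $\min\{c,d\}$;
\item a hypersurface of dimension $3$;
\item a hypersurface of dimension $4$, provided that $\max\{c,d\} \geq 6$.
\end{enumerate}
\end{prop}

\begin{proof}
Failure to extend is preserved by duality, and by Lemma \ref{lem:6.1} it will persist in each example below when copies of $\mathbf{Q}_p/\mathbf{Z}_p$ and $\mu_{p^\infty}$ are added to $G_0$. So it suffices to treat the types $(g,g)$, $(2,2)$ and $(6,2)$ respectively.

Let $E$ be a supersingular elliptic curve over $k$. A subbundle of $\cO^g$ determines a subgroup of $\alpha_p^g \subset E^g$, namely the Frobenius kernel of the associated vector group. The tautological line bundle thus gives a nonconstant family of subgroups of $E^g$ over $\mathbf{P}^{g-1}$. Applying Lemma \ref{lem:6.1} to the cone proves (1). For (2), take $g = 2$ and pull back to the quadric $\mathbf{P}^1 \times \mathbf{P}^1 \subset \mathbf{P}^3$.

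For (3), let $G_0$ be the square of a one-dimensional formal group of height $4$. It has type $(6,2)$, and the kernel of the third iterate of its Frobenius is $\alpha_{p^3}^2$. Let $x,y$ be the additive coordinates on this subgroup. Let $\mathcal{Y}$ be the projective $k$-scheme parametrizing locally free quotients $Q$ of rank $3$ of the span of
\[
x,\ x^p,\ x^{p^2},\ y,\ y^p,\ y^{p^2}
\]
to which the $p$-th power map descends. The kernel of such a quotient cuts out a finite locally free subgroup of $\alpha_{p^3}^2$ of order $p^3$.

Consider the four sections
\[
x \wedge x^p \wedge x^{p^2}, \qquad x \wedge x^p \wedge y, \qquad x \wedge y \wedge y^p, \qquad y \wedge y^p \wedge y^{p^2}
\]
of the ample line bundle $\det Q$. They have no common zero. Indeed, if the iterates of $x$ span a subspace of dimension $i$ in a geometric fiber of $Q$, then the first $i$ iterates of $x$ and the first $3-i$ iterates of $y$ form a basis. So the sections define a finite map $\mathcal{Y} \to \mathbf{P}^3$. The subgroups $y = a_0x+a_1x^p+a_2x^{p^2}$ form an open subscheme $\mathbf{A}^3 \subset \mathcal{Y}$, on which this map is
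\[
(1 : a_2 : a_1^{p+1}-a_0^pa_2 : a_0^m), \qquad m = 1+p+p^2.
\]

Now let
\[
S = k[s,t,u,v,z]/(z^{p+1}-s^pv-t^pu),
\]
where $s,t,u,v,z$ have degrees $1,1,m,m,p+1$. This is a hypersurface of dimension $4$ with singular locus $s = t = z = 0$, so it is normal. Map the open set $s \neq 0$ to $\mathcal{Y}$ by
\[
a_0 = t/s, \qquad a_1 = z/s^{p+1}, \qquad a_2 = u/s^m.
\]
Since $m+p = (p+1)^2$, the composite to $\mathbf{P}^3$ is $(s^m : u : v : t^m)$, which is defined away from the vertex. By normality of $S$ and finiteness of $\mathcal{Y} \to \mathbf{P}^3$, the map to $\mathcal{Y}$ is also defined away from the vertex. The $a_i$ are nonconstant of degree $0$, so Lemma \ref{lem:6.1} applies to the pullback of the universal subgroup.
\end{proof}

For $d = 2$, the bound in Theorem \ref{thm:4.4} is $4$ when $2 \leq c \leq 5$, and it is $5$ when $c = 6,7$. Parts (2) and (3) of Proposition \ref{prop:6.2} show that it is optimal in these cases. Together with duality, this proves the second assertion of Theorem \ref{thm:1.2}.

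The example in part (1) is the $p$-divisible group of an abelian scheme of relative dimension $g$. Hence the bound $3$ which Theorem \ref{thm:1.3} gives for abelian surfaces over regular schemes is optimal. Finally, the same construction applies to the cone over the Grassmannian of $\lfloor g/2 \rfloor$-planes in $k^g$, for $g \geq 2$. The local ring at its vertex is factorial of dimension $\lfloor g^2/4 \rfloor+1$, and the quotient of $E^g$ has constant $\ell$-power torsion and does not extend. So the quadratic growth of the bound in Proposition \ref{prop:5.1} is necessary. We do not know whether a linear bound suffices for complete intersections.

\end{document}
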